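\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Explicit estimates beyond the Riemann hypothesis for quadratic $L$-functions over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\chi$ be a primitive quadratic character modulo a polynomial of degree $d$ over $\F_q$. The Riemann hypothesis gives cancellation in $\chi$ over the primes of a given norm only when that norm exceeds about $d^2$. We show that from a constant multiple of $d^{3/2}$ onwards, in all but a bounded number of degrees, each sign is taken by nearly a quarter of the primes or more. As a consequence, the factor $2$ in the function field form of Littlewood's bounds on the $1$-line is lowered to $\sqrt3$ for $|L(s,\chi)|$ and $|1/L(s,\chi)|$, and to $7/4$ for $|L'(s,\chi)/L(s,\chi)|$. The estimates are explicit and hold for every such character over every finite field.
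\end{abstract}

\section{Introduction}\label{intro}

Upper bounds for the logarithmic derivative and the reciprocal of an $L$-function near the $1$-line are a basic tool for counting primes and for summing the M\"obius function. For the Riemann zeta function, Leong \cite{leong} gave explicit bounds of order $\log t$ for both quantities, and showed that $1/\zeta(1+it)\ll(\log t)^{2/3}(\log\log t)^{1/4}$. Since then a zero-free half-plane has been announced \cite{openai}, followed by a formal proof of the Riemann hypothesis for Dirichlet $L$-functions, due to Alp\"oge with Claude (see \cite{banks}). We use neither result, but they direct attention to the question that the Riemann hypothesis leaves open.

That question goes back to Littlewood \cite{littlewood1,littlewood2}. The Riemann hypothesis gives
\begin{equation}\label{littlewood}
\max\left\{\frac{|\zeta(1+it)|}{e^\gamma},\ \frac{\zeta(2)}{e^\gamma|\zeta(1+it)|},\ \left|\frac{\zeta'(1+it)}{\zeta(1+it)}\right|\right\}\le(2+o(1))\log\log t,
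\end{equation}
and similar bounds for Dirichlet $L$-functions. The true factor is conjectured to be $1$ instead of $2$ (see \cite{gs1,gs2}). Recent work sharpens the lower order terms in \eqref{littlewood}, but leaves this factor unchanged \cite{chirre,dong}. It arises because the explicit formula says nothing useful about the primes below $(\log t)^2$, which are therefore estimated trivially.

The same obstacle is present over $\F_q[T]$, where the Riemann hypothesis is Weil's theorem \cite{weil}. For a character modulo a polynomial of degree $d$, Weil's bound for the sum over primes of degree $n$ is trivial when $q^n\le(d-1)^2$. Accordingly, the published bounds for quadratic $L(1,\chi)$ and for class numbers have the factor $2$; see Lumley \cite[Proposition~1.4]{lumley}, and compare Ihara \cite{ihara} for logarithmic derivatives.

In this article we go below Weil's range for quadratic characters. Let $S_n$ be the mean of $\chi$ over the prime powers of degree $n$, weighted by the von Mangoldt function. Theorem~\ref{main theorem} states that for every integer $a\ge1$ and any $r$ distinct degrees $n_1,\dots,n_r\ge3a$,
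\begin{equation}\label{intro inequality}
|S_{n_1}|+\dots+|S_{n_r}|\le\frac r2+\sqrt r+5rdq^{1-2a}.
\end{equation}
Thus $|S_n|$ exceeds $1/2$ appreciably in only boundedly many degrees with $q^n\gg d^{3/2}$. Some exceptional degrees have to be allowed. Indeed, let $q$ be odd and take the modulus $T^{q^j}+T$. This polynomial maps $\F_{q^{2j}}$ into $\F_{q^j}$, whose elements are squares in $\F_{q^{2j}}$. Hence $|S_{2j}|=1-1/d$, although $q^{2j}=d^2$.

The proof compares different degrees with one another. We bound $|S_n|$ by the proportion of dimensions on which a matrix $\Omega_n$ agrees with a matrix $A$ that is independent of $n$. The graphs of the $\Omega_n$ are vector bundles on the projective line which are as balanced as possible, and their heights form a geometric progression. We show that no single matrix can agree with many of them in much more than half of the dimensions.

Several ingredients have well-known origins. Treating Frobenius powers of a variable as nearly independent variables is the idea behind the method of Stepanov and Bombieri \cite{stepanov,bombieri}. Rapidly increasing heights are familiar from Roth's theorem, and filtrations are used to measure instability as in \cite{fw,totaro}. The second moment argument in Lemma~\ref{many subspaces} is modelled on the convergence proof for the perceptron \cite{novikoff}.

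We stress two limitations. We do not reach the conjectured factor $1$. Also, the argument depends on the Frobenius map, so it does not improve \eqref{littlewood} for $\zeta(s)$ itself.

\section{Main results}\label{main results}

We first fix our notation, and then state the consequences of Theorem~\ref{main theorem}.

\subsection{Properties of quadratic $L$-functions}

Let $q$ be any prime power. Throughout, $Q\in\F_q[T]$ is monic of degree $d\ge1$, and $\chi$ is a primitive Dirichlet character of order $2$ modulo $Q$. The letter $P$ denotes a prime, that is, a monic irreducible polynomial. We write $|f|=q^{\deg f}$, $s=\sigma+it$, and
\begin{equation*}
m:=\log_qd=\log_q\log_q|Q|.
\end{equation*}
The quantity $m$ takes the place of $\log\log t$ in \eqref{littlewood}, and $(1-1/q)^{-1}$ takes the place of $\zeta(2)$.

Let $L(s,\chi)=\sum_f\chi(f)|f|^{-s}$, where all sums over $f$ run over monic polynomials. Put $\Lambda(f)=\deg P$ if $f$ is a positive power of a prime $P$, and $\Lambda(f)=0$ otherwise. Then $\sum_{\deg f=n}\Lambda(f)=q^n$, and we define
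\begin{equation*}
S_n:=q^{-n}\sum_{\deg f=n}\Lambda(f)\chi(f).
\end{equation*}
By Weil's theorem (see \cite[Chapters~4 and~9]{rosen}), $L(s,\chi)$ is a polynomial in $q^{-s}$ of degree less than $d$, whose inverse roots have modulus $\sqrt q$ or $1$. Therefore
\begin{equation}\label{weil bound}
|S_n|\le\min\{1,\,dq^{-n/2}\},
\end{equation}
and for $\sigma>1/2$ we have
\begin{equation}\label{series}
\log L(s,\chi)=\sum_{n\ge1}\frac{S_n}{n}q^{n(1-s)},\qquad
-\frac{L'(s,\chi)}{L(s,\chi)}=\log q\sum_{n\ge1}S_nq^{n(1-s)}.
\end{equation}

\subsection{Bounds on sums over primes}

\begin{corollary}\label{cor primes}
Let $0<\eta\le1/2$. Among the integers $n$ with
\begin{equation*}
q^n\ge\left(10q^3d/\eta\right)^{3/2},
\end{equation*}
at most $4/\eta^2$ satisfy $|S_n|\ge1/2+\eta$. For each of the others, each of the values $1$ and $-1$ is taken by $\chi$ on a proportion at least $1/4-\eta/2-O(q^{-n/3})$ of the primes of degree $n$. The implied constant is absolute.
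\end{corollary}

\subsection{Bounds on $|L'(s,\chi)/L(s,\chi)|$}

\begin{corollary}\label{cor logder}
For $\sigma\ge1$ and all real $t$, we have
\begin{equation*}
\left|\frac{L'(s,\chi)}{L(s,\chi)}\right|\le\left(\frac74m+3\sqrt m+15\right)\log q.
\end{equation*}
\end{corollary}

\subsection{Bounds on $|1/L(s,\chi)|$ and $|L(s,\chi)|$}

\begin{corollary}\label{cor recip}
For $\sigma\ge1$ and all real $t$, we have
\begin{equation*}
\left|\frac1{L(s,\chi)}\right|\le\sqrt3\,e^\gamma\left(1-\frac1q\right)\left(m+2\sqrt m+13\right)
\end{equation*}
and
\begin{equation*}
|L(s,\chi)|\le\sqrt3\,e^\gamma\left(m+2\sqrt m+13\right).
\end{equation*}
\end{corollary}

\begin{corollary}\label{cor class}
Let $q$ be odd and fixed, and let $Q$ be monic and squarefree of degree $2g+1$. As $g\to\infty$, the class number $h$ of $\F_q(T,\sqrt Q)$ satisfies
\begin{equation*}
\frac{q}{q-1}\cdot\frac{q^g}{(\sqrt3+o(1))e^\gamma\log_qg}\le h\le(\sqrt3+o(1))e^\gamma q^g\log_qg.
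\end{equation*}
\end{corollary}

\section{Some preliminaries}\label{preliminaries}

Let $\F$ be an algebraic closure of $\F_q$. The degree of a rational function is the larger of the degrees of its numerator and denominator, in lowest terms. For an operator $B$ on a finite-dimensional space, $\rk B$ denotes its rank divided by the dimension of the space. Tensoring $B$ with an identity operator does not change $\rk B$. We write $[B,C]=BC-CB$.

\subsection{The character as a rational function}

For $x\in\F_{q^n}$, let $f_x(T)=\prod_{i=0}^{n-1}(T-x^{q^i})$. A monic $f$ of degree $n$ equals $f_x$ for exactly $\Lambda(f)$ elements $x$, so
\begin{equation}\label{points}
S_n=q^{-n}\sum_{x\in\F_{q^n}}\chi(f_x).
\end{equation}

Suppose that $q$ is odd. Then $Q$ is squarefree and $\chi$ is the Jacobi symbol, given by $\chi(f)=\prod_{Q(\alpha)=0}f(\alpha)^{(q-1)/2}$. For $b\ge0$, put
\begin{equation*}
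\Phi_b(x):=Q(x)^{(q^b-1)/2}.
\end{equation*}
Then $\chi(f_x)=\pm\Phi_n(x)$ on $\F_{q^n}$, with a sign independent of $x$.

Suppose instead that $q$ is even. Then $\chi$ is the character of an Artin--Schreier extension $y^2+y=G(T)$ which is unramified at infinity. We may choose $G\in\F_q(T)$ to be regular at infinity and to have only poles of odd order. These poles are the roots of the conductor $Q$, and a pole of order $k$ is a root of multiplicity $k+1$. For these standard facts see \cite[Chapter~12]{rosen} and \cite[\S3.7]{stichtenoth}. For $b\ge0$, put
\begin{equation*}
\Phi_b(x):=\sum_{1\le2^j<q^b}G(x)^{2^j}.
\end{equation*}
If $x\in\F_{q^n}$ and $Q(x)\ne0$, then $\Phi_n(x)\in\F_2$ and $\chi(f_x)=(-1)^{\Phi_n(x)}$.

Let $*$ denote multiplication when $q$ is odd, and addition when $q$ is even. In both cases,
\begin{equation}\label{cocycle}
\Phi_{b+c}(x)=\Phi_b(x)*\Phi_c(x^{q^b}),\qquad\deg\Phi_b\le\tfrac12dq^b.
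\end{equation}

\subsection{Multiplication operators}

Let $\K$ be a field containing $\F$, and let $V$ be the space of polynomials over $\K$ of degree less than $q$. By writing exponents in base $q$, we identify $V^{\otimes\ell}$ with the polynomials of degree less than $q^\ell$.

Let $R_n$ be the space of functions from $\F_{q^n}$ to $\K$. For $i$ modulo $n$, let $x_i\in R_n$ be the function $x\mapsto x^{q^i}$. The monomials $\prod_ix_i^{e_i}$ with $0\le e_i<q$ form a basis of $R_n$. Thus $R_n=V^{\otimes n}$, where the factors, which we call \textit{sites}, are indexed by the residues modulo $n$.

Let $\phi=\phi_1/\phi_2\in\F(x)$ be in lowest terms, of degree $D$. We call a $\K$-linear operator $\tilde\phi$ on $V^{\otimes\ell}$ a \textit{model} of $\phi$ if
\begin{equation*}
\tilde\phi(\phi_2v)=\phi_1v\qquad\text{whenever}\qquad\deg v<q^\ell-D.
\end{equation*}
A model always exists. If $\phi\ne0$ it can be chosen invertible, since the map prescribed above is injective.

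\begin{lemma}\label{local}
Let $\ell\le n$, and let a model $\tilde\phi$ act on the sites $i,\dots,i+\ell-1$ of $R_n$. Let $B$ be multiplication by $\phi(x_i)$, taken to be $0$ at its poles. Then
\begin{equation*}
\rk(B-\tilde\phi)\le2Dq^{-\ell}.
\end{equation*}
\end{lemma}

\begin{proof}
We may assume that $D<q^\ell$. Consider the functions $w=\phi_2(x_i)v(x_i)\mu$, where $\deg v<q^\ell-D$ and $\mu$ is a basis monomial in the other $n-\ell$ sites. They span a subspace of codimension $Dq^{n-\ell}$. For each of them $\tilde\phi w=\phi_1(x_i)v(x_i)\mu$, so $(B-\tilde\phi)w$ is supported on the zeros of $\phi_2(x_i)$. There are at most $D$ such zeros. Hence the rank is at most $Dq^{n-\ell}+D$.
\end{proof}

\subsection{A matrix with invertible polar parts}

Fix $a\ge1$, let $X$ be an indeterminate, and put $Y=X^{q^a}$. We use the basis $1,X,\dots,X^{q^a-1}$ of $\F(X)$ over $\F(Y)$. Let $\partial$ be the operator on $\F(X)$ which applies $\mathrm d/\mathrm dY$ to each coordinate in this basis, and let $E$ be multiplication by $\Phi_{a+1}(X)$. Define
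\begin{equation}\label{Omega}
\Omega:=\begin{cases}
E^{-1}\partial E-\partial&\text{if $q$ is odd},\\
[\partial,E]&\text{if $q$ is even}.
\end{cases}
\end{equation}

\begin{lemma}\label{poles}
The operator $\Omega$ is $\F(Y)$-linear. Its matrix is $\Omega_0(Y)/Q(Y)$, where $\Omega_0$ has polynomial entries of degree at most $d$, and $\Omega_0(\alpha)$ is invertible for every root $\alpha$ of $Q$.
\end{lemma}

\begin{proof}
Let $M(Y)$ be the matrix of multiplication by $\Phi_a(X)$. Since $\Phi_{a+1}(X)=\Phi_a(X)*\Phi_1(Y)$, the product rule gives
\begin{equation}\label{Omega matrix}
\Omega=M^{-1}M'-\frac{Q'(Y)}{2Q(Y)}\quad(q\text{ odd}),\qquad\Omega=M'+G'(Y)\quad(q\text{ even}).
\end{equation}

Let $\alpha$ be a place of $\F(Y)$, with uniformiser $\tau=Y-\alpha$, or $\tau=1/Y$ if $\alpha=\infty$. There is one place $\beta$ of $\F(X)$ above it, with $\beta^{q^a}=\alpha$, and the ramification index is $q^a$. As $Q$ has coefficients in $\F_q$, it has the same order of vanishing at $\alpha$ and at $\beta$. Over the local ring at $\alpha$, our basis spans a fractional ideal $\mathfrak a$ of the local ring at $\beta$. This ideal is generated by $1$ if $\alpha$ is finite, and by $X^{q^a-1}$ otherwise.

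Suppose that $q$ is odd. If $\alpha$ is finite and $Q(\alpha)\ne0$, then $\Phi_a\mathfrak a=\mathfrak a$, so $M$, $M^{-1}$ and $\Omega$ are regular at $\alpha$. In general, put $e=\lfloor q^{-a}\ord_\beta\Phi_a\rfloor$. Then $\tau^{e+1}\mathfrak a\subset\Phi_a\mathfrak a\subset\tau^e\mathfrak a$. By the Smith normal form, $M=M_1\Delta M_2$, where $M_1,M_2$ are regular and invertible at $\alpha$, and $\Delta$ is diagonal with two scalar blocks $\tau^e$ and $\tau^{e+1}$. With a dot denoting $\mathrm d/\mathrm d\tau$,
\begin{equation*}
M^{-1}\dot M=M_2^{-1}\left(\Delta^{-1}M_1^{-1}\dot M_1\Delta+\Delta^{-1}\dot\Delta\right)M_2+M_2^{-1}\dot M_2.
\end{equation*}
The first term in the brackets has at most a simple pole, confined to one off-diagonal block. So $M^{-1}\dot M$ has at most a simple pole, and the eigenvalues of its residue lie in $\{e,e+1\}$. At infinity we have $M'=-\tau^2\dot M$, so $\Omega$ is regular there. At a root of $Q$ we have $\ord_\beta\Phi_a=(q^a-1)/2$, and so $e=0$. By \eqref{Omega matrix}, $\Omega$ has a simple pole there, whose residue has eigenvalues in $\{-1/2,1/2\}$. This residue is invertible.

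Now suppose that $q$ is even. Away from the roots of $Q$, including at infinity, we have $\Phi_a\mathfrak a\subset\mathfrak a$. Thus $M$ and $G$ are regular there, and so is $\Omega$. Let $\alpha$ be a pole of $G$ of order $k$. As $k$ is odd, $G'$ has a pole of order exactly $k+1$. Moreover $\ord_\beta\Phi_a=-kq^a/2$, so $\tau^{(k+1)/2}\Phi_a$ vanishes at $\beta$. Hence $M_0:=\tau^{(k+1)/2}M$ is regular at $\alpha$, and $M_0(\alpha)$ is nilpotent. From
\begin{equation*}
\tau^{k+1}M'=\tau^{(k+1)/2}M_0'-\tfrac{k+1}2\,\tau^{(k-1)/2}M_0
\end{equation*}
we see that $\tau^{k+1}\Omega$ is regular at $\alpha$, and that its value there is a non-zero scalar plus a nilpotent matrix. This value is invertible.

In both cases $Q\Omega$ is a polynomial matrix which is invertible at the roots of $Q$. Its degree is at most $d$ because $\Omega$ is regular at infinity.
\end{proof}

\subsection{Heights of subspaces}

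Let $Z$ be an indeterminate. A subspace $J$ of $\F(Z)^{2H}$ is the generic fibre of a unique subbundle $\mathcal J$ of the trivial bundle $\cO^{2H}$ on the projective $Z$-line. Its \textit{height} is $\hgt J:=-\deg\mathcal J\ge0$. We recall that
\begin{equation}\label{submodular}
\hgt(J+J')+\hgt(J\cap J')\le\hgt J+\hgt J'.
\end{equation}
Indeed, the degrees of the sheaves $\mathcal J+\mathcal J'$ and $\mathcal J\cap\mathcal J'$ add up to $\deg\mathcal J+\deg\mathcal J'$, and saturating a subsheaf does not lower its degree.

We say that a subspace $\Gamma\subset\F(Z)^{2H}$ of dimension $H$ is \textit{$\delta$-balanced} if $\hgt\Gamma=\delta H$ and, for every subspace $J$,
\begin{equation}\label{balanced}
2\dim(J\cap\Gamma)-\dim J\le\frac{\hgt J+\dim J}{\delta}.
\end{equation}

\begin{lemma}\label{graph}
Let $\Omega=\Omega_0/Q$ be a $\rho\times\rho$ matrix over $\F(Y)$ with the properties stated in Lemma~\ref{poles}. Put $Z=Y^\nu$ for an integer $\nu\ge1$, and identify $\F(Y)$ with $\F(Z)^\nu$ by the basis $1,Y,\dots,Y^{\nu-1}$. Then the graph $\Gamma=\{(v,\Omega v):v\in\F(Y)^\rho\}$ is a $(d/\nu)$-balanced subspace of $\F(Z)^{2\rho\nu}$.
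\end{lemma}

\begin{proof}
On the projective $Y$-line, consider the sequence
\begin{equation*}
0\longrightarrow\cO(-d)^\rho\longrightarrow\cO^{2\rho}\longrightarrow\cO(d)^\rho\longrightarrow0,
\end{equation*}
with the maps $v\mapsto(Qv,\Omega_0v)$ and $(v,w)\mapsto Qw-\Omega_0v$. Here $Q$ and $\Omega_0$ are viewed as forms of degree $d$. At every point, including infinity, at least one of them is invertible. So the sequence is exact on every fibre.

We twist by $\cO(\nu-1)$ and push forward along the finite map $\pi:Y\mapsto Y^\nu$, which preserves exactness. The basis $1,Y,\dots,Y^{\nu-1}$ gives
\begin{equation*}
\pi_*\cO(\nu-1+e)=\bigoplus_{i=0}^{\nu-1}\cO\left(\left\lfloor\frac{\nu-1+e-i}{\nu}\right\rfloor\right).
\end{equation*}
This bundle has degree $e$, each summand has degree within $1$ of $e/\nu$, and for $e=0$ it is the trivial bundle. Put $\delta=d/\nu$. It follows that the subbundle $\mathcal G$ belonging to $\Gamma$ has degree $-\delta\rho\nu$, and is a sum of line bundles of degree at most $1-\delta$. The quotient by $\mathcal G$ is a sum of line bundles of degree at most $1+\delta$.

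In a sum of line bundles of degree at most $\lambda$, a subsheaf of rank $c$ has degree at most $\lambda c$. Apply this to $\mathcal J\cap\mathcal G$, of rank $c=\dim(J\cap\Gamma)$, and to the image of $\mathcal J$ in the quotient. We obtain
\begin{equation*}
-\hgt J\le(1-\delta)c+(1+\delta)(\dim J-c),
\end{equation*}
which rearranges to \eqref{balanced}.
\end{proof}

In the next lemma, the subspace $W$ need not be linear over $\F(Z)$, and there is no assumption on its height.

\begin{lemma}\label{many subspaces}
For $1\le j\le r$, let $\Gamma_j$ be a $\delta_j$-balanced subspace of $\F(Z)^{2H}$, where $\delta_1\ge1$ and $\delta_{j+1}\ge2\delta_j$. Let $\K$ be a subfield over which $\F(Z)$ has finite degree, and let $W$ be a $\K$-subspace of $\F(Z)^{2H}$ of half the full dimension. Then
\begin{equation*}
\sum_{j=1}^r\frac{\dim_\K(W\cap\Gamma_j)}{\dim_\K W}\le\frac r2+\sqrt r.
\end{equation*}
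\end{lemma}

\begin{proof}
We write $\dim$ for $\dim_\K$ divided by $[\F(Z):\K]$, so that $\dim W=H$. For $0\le j\le r$ and $k\ge0$, define $\F(Z)$-subspaces $J_j^k$ as follows. Let $J_j^0$ be the whole space, and for $k\ge1$ let
\begin{equation*}
J_0^k=0,\qquad J_{j+1}^k=J_j^k+\left(J_j^{k-1}\cap\Gamma_{j+1}\right).
\end{equation*}
By induction on $j$, the spaces $J_j^k$ decrease with $k$ and vanish for $k>j$. In particular, the two summands above meet in $J_j^k\cap\Gamma_{j+1}$. Writing $I_k=J_j^k\cap\Gamma_{j+1}$, we therefore have
\begin{align}
\dim J_{j+1}^k&=\dim J_j^k+\dim I_{k-1}-\dim I_k,\label{dim step}\\
\hgt J_{j+1}^k&\le\hgt J_j^k+\hgt I_{k-1}-\hgt I_k,\nonumber\\
\dim(W\cap J_{j+1}^k)&\ge\dim(W\cap J_j^k)+\dim(W\cap I_{k-1})-\dim(W\cap I_k).\nonumber
\end{align}
The second line is \eqref{submodular}. The third holds because $W\cap J_{j+1}^k$ contains $(W\cap J_j^k)+(W\cap I_{k-1})$. When we sum over $k\ge1$, the terms involving $I_k$ telescope, leaving only $I_0=\Gamma_{j+1}$. Hence
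\begin{equation}\label{first moment}
\sum_{k\ge1}\dim J_j^k=jH,\qquad\sum_{k\ge1}\hgt J_j^k\le(\delta_1+\dots+\delta_j)H,
\end{equation}
and
\begin{equation}\label{domination}
\sum_{j=1}^r\dim(W\cap\Gamma_j)\le\sum_{k\ge1}\dim(W\cap J_r^k)\le\sum_{k\ge1}\min\{H,\dim J_r^k\}.
\end{equation}

Our hypotheses give $\delta_1+\dots+\delta_j\le\delta_{j+1}$ and $2j\le2^j\le\delta_{j+1}$. So \eqref{balanced} and \eqref{first moment} imply
\begin{equation*}
2\sum_{k\ge1}\dim I_k\le jH+\frac{(\delta_1+\dots+\delta_j+j)H}{\delta_{j+1}}\le\left(j+\frac32\right)H.
\end{equation*}
Let $\Sigma_j=\sum_{k\ge1}(2k-1)\dim J_j^k$. By \eqref{dim step} and partial summation,
\begin{equation*}
\Sigma_{j+1}-\Sigma_j=H+2\sum_{k\ge1}\dim I_k\le\left(j+\frac52\right)H,
\end{equation*}
and therefore $\Sigma_r\le(r^2/2+2r)H$.

For $0\le u\le1$, let $\kappa(u)$ be the number of $k\ge1$ with $\dim J_r^k>2Hu$. Then
\begin{equation*}
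\int_0^1\kappa(u)\,\mathrm du=\frac r2,\qquad\int_0^1\kappa(u)^2\,\mathrm du=\frac{\Sigma_r}{2H}\le\frac{r^2}4+r,
\end{equation*}
so $\kappa$ has variance at most $r$. The right-hand side of \eqref{domination}, divided by $H$, is
\begin{equation*}
2\int_0^{1/2}\kappa(u)\,\mathrm du\le\frac r2+\int_0^1\left|\kappa(u)-\frac r2\right|\mathrm du\le\frac r2+\sqrt r,
\end{equation*}
by the Cauchy--Schwarz inequality.
\end{proof}

\section{Estimates for sums over primes}\label{section primes}

\begin{theorem}\label{main theorem}
Let $a\ge1$ be an integer, and let $\mathcal N$ be a set of $r$ integers, each at least $3a$. Then
\begin{equation*}
\sum_{n\in\mathcal N}|S_n|\le\frac r2+\sqrt r+5rdq^{1-2a}.
\end{equation*}
\end{theorem}

\begin{proof}
If $q^n>dq^{2a}$, then \eqref{weil bound} gives $|S_n|\le(dq^{-2a})^{1/2}\le\frac12+\frac12dq^{-2a}$. Such degrees may be removed from $\mathcal N$, so we assume that
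\begin{equation}\label{slope}
dq^{2a-n}\ge1\qquad\text{for all }n\in\mathcal N.
\end{equation}
We work over $\K=\F(\xi)$, where $\xi$ is an indeterminate. Let $\partial$ act on $R_n$ by differentiation at the site $0$, that is, by $x_0^e\mapsto ex_0^{e-1}$ for $0\le e<q$.

\medskip\noindent\textit{Step 1: a large sum gives a commutator of small rank.}
Let $U$ be multiplication by $\Phi_n$ on $R_n$, taken to be $0$ at the roots of $Q$. Suppose that $d_n\le d$ of these roots lie in $\F_{q^n}$. On the other points $\Phi_n$ has two possible values. By \eqref{points}, the less frequent value occurs $(q^n-d_n-q^n|S_n|)/2$ times. If $\epsilon$ is the other value, then
\begin{equation}\label{commutator}
\rk[U,\partial]=\rk[U-\epsilon,\partial]\le2\rk(U-\epsilon)\le1-|S_n|+dq^{-n}.
\end{equation}

\medskip\noindent\textit{Step 2: splitting $U$ into three parts.}
The function $\Phi_n$ on $\F_{q^n}$ is invariant under $x\mapsto x^q$. So by \eqref{cocycle} it equals
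\begin{equation*}
\Phi_a(x_{-2a})*\Phi_{a+1}(x_{-a})*\Phi_{n-2a-1}(x_1).
\end{equation*}
We replace each part by a model, chosen invertible when $q$ is odd.

For the first part, choose a model $B$ of $\Phi_a$ on $V^{\otimes3a}$, and let it act on the sites $-2a,\dots,a-1$. We use the same $B$ for every $n$. For the third part, choose a model $C$ on the sites $1,\dots,n-1$. It commutes with $\partial$.

For the second part, read all $n$ sites in the order $-a,\dots,n-a-1$. This identifies $R_n$ with the polynomials over $\K$ of degree less than $q^n$ in a variable $X$. On setting $X^{q^n}=\xi$, it identifies $R_n$ as a $\K$-vector space with the field $\F(X)$. Multiplication by $\Phi_{a+1}(X)$ in this field is a model of $\Phi_{a+1}$, and it is the operator $E$ of \eqref{Omega}. Furthermore, our $\partial$ is now the operator $\partial$ of \eqref{Omega}. Indeed, both are $\K$-linear, and with $Y=X^{q^a}$ both send the basis element $X^iY^j$, where $i<q^a$ and $j<q^{n-a}$, to $jX^iY^{j-1}$.

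Let $\tilde U=C*E*B$. By Lemma~\ref{local} and \eqref{cocycle}, the three replacements change $U$ by operators of normalised rank at most $dq^{-2a}$ for $B$, $dq^{a+1-n}$ for $E$, and $dq^{-2a}$ for $C$. Since $n\ge3a$, we get $\rk(U-\tilde U)\le(q+2)dq^{-2a}$. Combined with \eqref{commutator}, this gives
\begin{equation}\label{model commutator}
\rk[\tilde U,\partial]\le1-|S_n|+(2q+5)dq^{-2a}\le1-|S_n|+5dq^{1-2a}.
\end{equation}

Write $\Omega_n$ for the operator \eqref{Omega}, regarded as acting on $R_n$. If $q$ is odd, put $A=B\partial B^{-1}-\partial$. Then
\begin{equation*}
[\tilde U,\partial]=CE\left(B\partial B^{-1}-E^{-1}\partial E\right)B=CE(A-\Omega_n)B.
\end{equation*}
If $q$ is even, put $A=[B,\partial]$. Then $[\tilde U,\partial]=A-\Omega_n$. In both cases \eqref{model commutator} becomes
\begin{equation}\label{kernel}
|S_n|\le1-\rk(A-\Omega_n)+5dq^{1-2a}.
\end{equation}

\medskip\noindent\textit{Step 3: comparing the degrees.}
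Put $Z=X^{q^{n-a}}=Y^{q^{n-2a}}$. Then $Z^{q^a}=\xi$, so the extension $\F(Z)$ of $\K$ is the same for every $n$. Its basis $1,Z,\dots,Z^{q^a-1}$ is the monomial basis of the sites $-2a,\dots,-a-1$. Thus, with tensor products over $\K$,
\begin{equation*}
R_n=\F(Z)\otimes V^{\otimes2a}\otimes V^{\otimes(n-3a)}.
\end{equation*}
The second factor consists of the sites $-a,\dots,a-1$, and the third of the sites $a,\dots,n-2a-1$. The operator $A$ acts only on the first two factors, and its action there does not depend on $n$.

Let $n^*$ be the largest element of $\mathcal N$. Tensoring $R_n$ with $V^{\otimes(n^*-n)}$, on which our operators act trivially, we place all of them on the single space
\begin{equation*}
\F(Z)\otimes V^{\otimes(n^*-a)}=\F(Z)^H,\qquad H=q^{n^*-a},
\end{equation*}
with its monomial basis. This does not affect \eqref{kernel}. Let $W$ and $\Gamma_n$ be the graphs of $A$ and $\Omega_n$ in $\F(Z)^{2H}$. Then $W$ is a $\K$-subspace of half the full dimension, independent of $n$, and
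\begin{equation}\label{intersection}
1-\rk(A-\Omega_n)=\frac{\dim_\K(W\cap\Gamma_n)}{\dim_\K W}.
\end{equation}

On this space $\Omega_n$ is a direct sum of $q^{n^*-n}$ copies of the operator in Lemma~\ref{poles}. Lemma~\ref{graph} applies with $\nu=q^{n-2a}$, and the basis used there is our monomial basis, up to order. Hence $\Gamma_n$ is $dq^{2a-n}$-balanced. By \eqref{slope} the numbers $dq^{2a-n}$ are at least $1$, and they grow by a factor of at least $2$ as $n$ runs through $\mathcal N$ in decreasing order. By Lemma~\ref{many subspaces}, the sum of \eqref{intersection} over $n\in\mathcal N$ is at most $r/2+\sqrt r$. Summing \eqref{kernel} now proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor primes}]
Let $a$ be the least integer with $q^{2a}\ge10qd/\eta$. Then $q^{2a}<10q^3d/\eta$, so every $n$ in the stated range is at least $3a$. If $r$ of them satisfy $|S_n|\ge1/2+\eta$, then Theorem~\ref{main theorem} gives $r\eta\le\sqrt r+r\eta/2$. Hence $r\le4/\eta^2$.

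For the second assertion we use \eqref{points}. The elements of $\F_{q^n}$ which lie in a proper subfield or are roots of $Q$ number at most $2q^{n/2}+d=O(q^{2n/3})$. The remaining elements are the roots of the primes of degree $n$ not dividing $Q$, with $n$ roots for each prime. Since $|S_n|<1/2+\eta$, the assertion follows.
\end{proof}

\section{Estimates for $|L'(s,\chi)/L(s,\chi)|$}\label{section logder}

In this section and the next, we take
\begin{equation*}
a=\left\lceil\frac{m+\sqrt m+4}2\right\rceil\ge2.
\end{equation*}
With this choice,
\begin{equation}\label{a bounds}
2a\le m+\sqrt m+6,\qquad\sqrt a\le0.71\sqrt m+1.74,\qquad dq^{-2a}\le q^{-4-\sqrt m}.
\end{equation}
The function $(u^2+u+6)2^{-u}$ is decreasing for $u\ge0$, so
\begin{equation*}
5adq^{1-2a}\le\frac5{16}\left(m+\sqrt m+6\right)2^{-\sqrt m}\le\frac{15}8.
\end{equation*}
We apply Theorem~\ref{main theorem} to the set of $n$ with $3a<n\le4a$ and $|S_n|>1/2$. This set has at most $a$ elements, and therefore
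\begin{equation}\label{middle}
\sum_{3a<n\le4a}\max\left\{|S_n|-\frac12,\,0\right\}\le\sqrt a+\frac{15}8.
\end{equation}
For the larger degrees, \eqref{weil bound} and \eqref{a bounds} give
\begin{equation}\label{tail}
\sum_{n>4a}|S_n|\le\frac{dq^{-2a}}{\sqrt q-1}<0.16.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor logder}]
We use $|S_n|\le1$ for $n\le3a$, together with \eqref{middle} and \eqref{tail}. By \eqref{a bounds},
\begin{equation*}
\sum_{n\ge1}|S_n|\le3a+\frac a2+\sqrt a+2.04\le\frac74m+3\sqrt m+15.
\end{equation*}
The result follows from \eqref{series}.
\end{proof}

\section{Estimates for $|1/L(s,\chi)|$ and $|L(s,\chi)|$}\label{section recip}

\begin{proof}[Proof of Corollary \ref{cor recip}]
Put $N=3a\ge6$. We have $\sum_{n\le N}1/n\le\log N+\gamma+1/(2N)$ and $\sum_{3a<n\le4a}1/n\le\log(4/3)$. With \eqref{middle} and \eqref{tail}, these give
\begin{equation}\label{Theta}
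\Theta:=\sum_{n\le N}\frac1n+\sum_{n>N}\frac{|S_n|}n\le\log N+\gamma+\frac12\log\frac43+\frac{\sqrt a+2.54}N.
\end{equation}
By \eqref{series}, $\log|L(s,\chi)|\le\Theta$ for $\sigma\ge1$.

For the reciprocal, we keep the whole Euler factor at each prime of degree at most $N$. For $n>N$, the powers of these primes contribute to $S_n$ at most
\begin{equation*}
\varpi_n:=q^{-n}\sum_{\substack{\deg P\le N\\ \deg P\mid n}}\deg P\le q^{-n}\sum_{1\le j\le n/2}q^j\le2q^{-n/2}
\end{equation*}
in absolute value, and $\sum_{n>N}\varpi_n<0.61$. Hence for $\sigma\ge1$,
\begin{equation*}
\log\left|\frac1{L(s,\chi)}\right|\le\sum_{\deg P\le N}\log\left(1+\frac1{|P|}\right)+\sum_{n>N}\frac{|S_n|+\varpi_n}n.
\end{equation*}
We write $1+|P|^{-1}=(1-|P|^{-2})/(1-|P|^{-1})$ and expand the logarithms, which gives
\begin{align*}
-\sum_{\deg P\le N}\log\left(1-\frac1{|P|}\right)&=\sum_{n\le N}\frac1n+\sum_{n>N}\frac{\varpi_n}n,\\
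\sum_{\deg P\le N}\log\left(1-\frac1{|P|^2}\right)&\le-\sum_{n\le N}\frac1{nq^n}\le\log\left(1-\frac1q\right)+\frac1{Nq^N}.
\end{align*}
It follows that $\log|1/L(s,\chi)|\le\Theta+\log(1-1/q)+1.24/N$.

Since $N\sqrt{4/3}=2\sqrt3\,a$, we see from \eqref{Theta} that both $|L(s,\chi)|$ and $(1-1/q)^{-1}|1/L(s,\chi)|$ are at most
\begin{equation*}
\sqrt3\,e^\gamma\cdot2ae^z,\qquad\text{where}\qquad z=\frac{\sqrt a+4}{3a}<0.91.
\end{equation*}
In this range $e^z\le1+5z/3$. So by \eqref{a bounds},
\begin{equation*}
2ae^z\le2a+\frac{10}9\left(\sqrt a+4\right)\le m+2\sqrt m+13.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor class}]
The class number formula and the functional equation give $h=q^gL(1,\chi_Q)$, where $\chi_Q(f)=(Q/f)$; see \cite{rosen}. By quadratic reciprocity, $\chi_Q(f)$ equals $\chi(f)$ or $(-1)^{\deg f}\chi(f)$, according as $q\equiv1$ or $3$ modulo $4$. It remains to apply Corollary~\ref{cor recip} at $s=1$ or at $s=1+i\pi/\log q$, noting that $m=\log_qg+O(1)$.
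\end{proof}

\section{Concluding Remarks}

The lower order terms in Corollaries~\ref{cor logder} and~\ref{cor recip} have not been optimised. As stated, these bounds improve on those given by \eqref{weil bound} alone only once $m$ is a few hundred.

The leading constants can be written as
\begin{equation*}
\frac74=\frac32+\frac12\cdot\frac12,\qquad\sqrt3=\frac32\left(\frac43\right)^{1/2}.
\end{equation*}
They come from the trivial bound for $n\le3m/2$, and from the bound $1/2$ for $3m/2<n\le2m$. There is room for improvement in both ranges.

In the second range one expects $S_n=o(1)$ for almost all $n$, which would lower both constants to $3/2$. However, the term $r/2$ in Lemma~\ref{many subspaces} cannot be reduced for general $W$. To see this, take the direct sum of two copies of a configuration, and let $W$ be the first copy of the ambient space. Progress along these lines must therefore use some property of the operator $A$, whereas we have used only that it is independent of $n$.

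The restriction $n\ge3a$ ensures that the $3a$ sites occupied by $B$, and the $3a$ or so sites on which $E$ mainly acts, do not wrap around the cycle of $n$ sites. For smaller $n$ one could split $\Phi_n$ into more than three parts, but then more than one part would vary with $n$ in Step~3. We do not know how to handle this.

Finally, the comparison of degrees rests on the fact that the primes of degree $n$ all divide $T^{q^n}-T$. We know of no counterpart for the rational primes, and lowering the factor $2$ in \eqref{littlewood} remains an open problem.

\end{document}
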